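\documentclass[a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\rd}{\mathrm d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sigmap}{\sigma_{\mathrm p}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\begin{frontmatter}
\title{Embedded eigenvalues of block operator matrices\\ arising from ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linearization of a nonlinear Schr\"odinger equation at a ground state is a $2\times2$ block operator matrix which is self-adjoint in a Krein space. We ask whether it can have eigenvalues in the interior of its essential spectrum. We prove that it cannot for power nonlinearities, whatever the exponent and the dimension, nor for general nonlinearities in dimension one. In every dimension $d\ge2$, however, we construct a smooth nonlinearity with a stable ground state for which such an eigenvalue exists.
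\end{abstract}
\end{frontmatter}

%=====================================================================
\section{Introduction}
%=====================================================================

\noindent
Let $A$ and $D$ be self-adjoint operators in Hilbert spaces $\mathcal H_+$ and $\mathcal H_-$, and let $B:\mathcal H_-\to\mathcal H_+$ be bounded. The block operator matrix
\begin{equation}\label{S}
  S=\begin{bmatrix}A&B\\-B^*&D\end{bmatrix}
\end{equation}
is self-adjoint in the Krein space $\mathcal H_+\oplus\mathcal H_-$ with $[x,x]=\|x_+\|^2-\|x_-\|^2$.

Much is known about where the non-real spectrum of $S$ can lie; see \cite{AMT10,BPT13,T08}. In particular, Giribet, Langer, Mart\'{\i}nez Per\'{\i}a, Philipp and Trunk \cite[Theorem~4.3]{GLMPT} proved that
\begin{equation}\label{GLMPT}
  \sigma(S)\setminus\R\subseteq\bigl\{\la\in\C\setminus\R:\|(A-\la)^{-1}B\|\ge1\text{ and }\|(D-\la)^{-1}B^*\|\ge1\bigr\}.
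\end{equation}
Enclosures of this kind cannot detect eigenvalues that are embedded in the essential spectrum. The present paper is about such eigenvalues, for one of the most studied operators of the form \eqref{S}.

Let $e^{i\omega t}Q(x)$, $\omega>0$, be a ground state of the nonlinear Schr\"odinger equation
\[
  i\partial_t\Psi+\Delta\Psi+g(|\Psi|^2)\Psi=0,\qquad x\in\R^d;
\]
the precise meaning is given in Section~\ref{sec:prelim}. The linearization at this solution is the operator \eqref{S} with $\mathcal H_\pm=L^2(\R^d)$ and
\begin{equation}\label{entries}
  A=-\Delta+\omega-g(Q^2)-g'(Q^2)Q^2,\qquad B=-g'(Q^2)Q^2,\qquad D=-A.
\end{equation}
Its essential spectrum is $(-\infty,-\omega]\cup[\omega,\infty)$. We call a real eigenvalue $\la$ \emph{embedded} if $|\la|>\omega$.

The absence of embedded eigenvalues is a standing hypothesis in the work on dispersive estimates \cite{ES06}, on asymptotic stability of solitons \cite{BP95,C01}, and on stable manifolds \cite{S09}. It has long been expected to hold for ground states; see the discussions in \cite{CM21,CPV05,MS11}. For $d=1$ and powers $g(s)=s^{(p-1)/2}$ it was proved by Perelman \cite{P01} for $p=5$ and by Krieger and Schlag \cite{KS06} for $p>5$. Marzuola and Simpson \cite{MS11} and Asad and Simpson \cite{AS11} gave numerically assisted verifications for particular equations, and Li and Yang \cite{LY25} proved it for the cubic equation in $\R^3$. We know of no earlier proof for general $p$ and $d$, and of no earlier counterexample for any nonlinearity.

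Our first main result is the enclosure
\begin{equation}\label{main}
  \sigmap(S)\subseteq[-\omega,\omega]\cup i\bigl[-\|B\|,\|B\|\bigr];
\end{equation}
see Theorem~\ref{t:main}. The new information is the exclusion of embedded eigenvalues. The enclosure holds without further assumptions if $d=1$. For $d\ge2$ it holds under either of two simple conditions, one on $g$ and one on $Q$. The condition on $g$ is satisfied by every power and by every sum of focusing powers. The proof uses no numerical information about $Q$.

Our second main result shows that some condition is needed. For every $d\ge2$ there are a nonlinearity $g\in C_c^\infty(0,\infty)$ and a ground state which satisfies the usual conditions for orbital stability, such that $S$ has an embedded eigenvalue; see Theorem~\ref{t:counter}. Thus the expectation mentioned above is correct for powers and wrong in general.

An embedded eigenfunction decays faster than $Q$, and its components have a fixed sign near infinity. The idea of following these signs towards the origin goes back to \cite{KS06,P01}, and comparison arguments are also used in \cite{LY25}. In the radial sector for $d\ge2$ the signs are not preserved. There we compare instead the mass which the eigenfunction moves across a sphere with the mass moved by a rescaling of $Q$. This step is in the spirit of the oscillation theory of fourth order equations of Leighton and Nehari \cite{LN58}. The comparison function, a combination of $Q$ and $x\cdot\nabla Q$, is familiar from Kwong's uniqueness proof \cite{K89}.

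Finally, in Section~\ref{sec:power} we apply the results to power nonlinearities, including the energy-critical one.

%=====================================================================
\section{Preliminaries}\label{sec:prelim}
%=====================================================================

\noindent
Let $d\ge1$ and $\omega>0$. We assume that $g$ is real-valued, $g\in C^1(0,\infty)$, and
\[
  |g(s)|+|sg'(s)|=O(s^{a})\quad\text{as }s\to0,\qquad\text{for some }a>0.
\]
Radial functions (even functions if $d=1$) are regarded as functions of $r=|x|$. We write $\rho(r)=r^{d-1}$, and we omit the area of the unit sphere in inner products of radial functions.

A \emph{profile} is a radial solution $Q\in C^2(\R^d)$ of
\begin{equation}\label{Q}
  -\Delta Q+\omega Q-g(Q^2)Q=0
\end{equation}
such that $Q'(r)<0$ for $r>0$ and $Q(r)\to0$ as $r\to\infty$. We set $P=-Q'$ and define, on $H^2(\R^d)$,
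\[
  L_-=A-B=-\Delta+\omega-g(Q^2),\qquad L_+=A+B=L_--2g'(Q^2)Q^2 .
\]
The form of $L_+$ on $H^1(\R^d)$ is denoted by $\fl$. A profile is called a \emph{ground state} if $L_+$ has exactly one negative eigenvalue, counted with multiplicity. The corresponding eigenfunction can then be chosen radial and positive.

We use Levinson's theorem in the following form \cite[Chapter~3, Theorem~8.1]{CL55}. If a constant matrix $M$ has distinct eigenvalues $\mu_j$ with eigenvectors $e_j$, and if $R\in L^1(1,\infty)$, then $Y'=(M+R)Y$ has a fundamental system $Y_j(r)=e^{\mu_jr}(e_j+o(1))$.

A profile decays exponentially by the maximum principle. Hence so do $g(Q^2)$ and $g'(Q^2)Q^2$, and Levinson's theorem gives
\begin{equation}\label{Qasymp}
  \rho^{1/2}e^{\sqrt\omega\,r}Q\to C>0,\qquad P/Q\to\sqrt\omega\qquad(r\to\infty).
\end{equation}
Since $L_-Q=0$ and $Q>0$, the operator $L_-$ is non-negative and its kernel is spanned by $Q$.

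For $x=(x_+,x_-)$ put $v=x_+-x_-$ and $w=-x_+-x_-$. Then $Sx=\la x$ is equivalent to
\begin{equation}\label{vw}
  L_-v=-\la w,\qquad L_+w=-\la v .
\end{equation}
Replacing $w$ by $-w$ changes $\la$ into $-\la$, so among real eigenvalues it suffices to consider positive ones. For these we may take $v$ and $w$ real. Eigenfunctions are continuously differentiable by elliptic regularity.

For $d\ge2$ the coefficients of a solution of \eqref{vw} with respect to a spherical harmonic of degree $\ell$ satisfy
\begin{equation}\label{sector}
  (L_-+cr^{-2})v=-\la w,\qquad(L_++cr^{-2})w=-\la v\qquad(r>0),
\end{equation}
where $c=\ell(\ell+d-2)$ and $L_\pm$ act as on radial functions. For $d=1$ the even and the odd part satisfy \eqref{sector} with $c=0$.

\begin{lem}\label{l:asymp}
Let $Q$ be a profile, $\la>\omega$ and $\kappa=\sqrt{\omega+\la}$. The solutions of \eqref{sector} with $v,w\in L^2((1,\infty);\rho\,\rd r)$ are the multiples of one real solution, for which
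\begin{equation}\label{vwasymp}
  \rho^{1/2}e^{\kappa r}(v,w,v',w')\to(1,1,-\kappa,-\kappa)\qquad(r\to\infty).
\end{equation}
\end{lem}

\begin{proof}
Up to coefficients in $L^1(1,\infty)$, the functions $\tilde v=\rho^{1/2}v$ and $\tilde w=\rho^{1/2}w$ satisfy $\tilde v''=\omega\tilde v+\la\tilde w$ and $\tilde w''=\omega\tilde w+\la\tilde v$. This system has the exponents $\pm\kappa$, with $\tilde v=\tilde w$, and $\pm i\sqrt{\la-\omega}$, with $\tilde v=-\tilde w$. A linear combination of the four solutions given by Levinson's theorem is square integrable only if it is a multiple of the one with exponent $-\kappa$.
\end{proof}

The next lemma rewrites \eqref{sector} as a system in which the nonlinearity no longer appears.

\begin{lem}\label{l:system}
Let $Q$ be a profile and $\la>0$, and set
\begin{equation}\label{vars}
  \theta=\frac vQ,\qquad m=\frac{\rho\,(Q'v-Qv')}{\la},\qquad
  \psi=\frac wP,\qquad\Pi=\rho\,(P'w-Pw').
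\end{equation}
Then \eqref{sector} is equivalent to
\begin{equation}\label{system}
\begin{aligned}
  -\theta'&=\frac{\la m}{\rho Q^2},&\qquad
  -m'&=\rho QP\psi+\frac{c}{\la r^2}\,\rho Q^2\theta,\\
  -\psi'&=\frac{\Pi}{\rho P^2},&\qquad
  -\Pi'&=\la\rho QP\theta+\frac{c-(d-1)}{r^2}\,\rho P^2\psi .
\end{aligned}
\end{equation}
For the solution \eqref{vwasymp}, the functions $\theta$ and $\psi$ are positive for large $r$, all four functions tend to zero, and $m=O(e^{-(\kappa+\sqrt\omega)r})$.
\end{lem}

\begin{proof}
We have $L_-Q=0$, and differentiation of \eqref{Q} gives $L_+P=-(d-1)r^{-2}P$. Therefore
\begin{equation}\label{gs}
  L_-(Q\theta)=-\frac{(\rho Q^2\theta')'}{\rho Q},\qquad
  L_+(P\psi)=-\frac{(\rho P^2\psi')'}{\rho P}-\frac{d-1}{r^2}P\psi,
\end{equation}
and \eqref{system} follows. The last statement is a consequence of \eqref{Q}, \eqref{Qasymp}, \eqref{vwasymp} and $\kappa>\sqrt\omega$.
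\end{proof}

%=====================================================================
\section{An enclosure for the point spectrum}\label{sec:encl}
%=====================================================================

\noindent
In this section we exclude embedded eigenvalues.

\begin{thm}\label{t:main}
Let $Q$ be a ground state and let $S$ be given by \eqref{S} and \eqref{entries}. Assume that one of the following conditions holds:
\begin{enumerate}
\item[\rm(a)] $d=1$;
\item[\rm(b)] there is $\sigma\in(0,2/d]$ such that $s\mapsto sg'(s)-\sigma g(s)$ is non-decreasing on $(0,Q(0)^2]$;
\item[\rm(c)] there is a real radial $z\in H^2(\R^d)$ with $L_+z=-Q$, $(z,Q)>0$ and $z(0)>0$.
\end{enumerate}
Then $S$ has no embedded eigenvalues, and
\[
  \sigmap(S)\subseteq[-\omega,\omega]\cup i\bigl[-\|B\|,\|B\|\bigr].
\]
\end{thm}

\begin{rem}
(i) If $Q$ lies on a differentiable branch of ground states, then $L_+\partial_\omega Q=-Q$. So (c) holds if the mass $\|Q\|^2$ and the amplitude $Q(0)$ both have a positive derivative with respect to $\omega$. The first requirement is the usual slope condition for stability.

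(ii) Conditions (a) and (b) do not involve stability. In particular, mass-supercritical equations are covered.

(iii) The theorem makes no claim about the thresholds $\pm\omega$, where Lemma~\ref{l:asymp} does not apply.
\end{rem}

The proof is based on two propositions. The first one holds for every profile.

\begin{prop}\label{p:nonradial}
Let $Q$ be a profile. If $d=1$, then $S$ has no embedded eigenvalues. If $d\ge2$, then every eigenfunction for an embedded eigenvalue is radial.
\end{prop}

\begin{proof}
Let $\la>\omega$ and suppose that an eigenfunction has a non-zero component, where either $d=1$ or $\ell\ge1$. In both cases $c\ge d-1$, so all coefficients on the right-hand sides of \eqref{system} are non-negative. Normalize the component by \eqref{vwasymp}.

Let $r_1\ge0$ be the smallest number such that $\theta$ and $\psi$ are positive on $(r_1,\infty)$. On this interval $m$ and $\Pi$ decrease strictly to zero, and so they are positive. Hence $\theta$ and $\psi$ are decreasing there. If $r_1>0$, this gives $\theta(r_1)>0$ and $\psi(r_1)>0$, contrary to the choice of $r_1$. Thus $r_1=0$, and
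\[
  m(0+)>0,\qquad\theta(0+)>0 .
\]
On the other hand, $v$ and $v'$ are bounded near zero. By \eqref{vars} we get $m(0+)=0$ if $d\ge2$, and also if $d=1$ and $v$ is even. If $d=1$ and $v$ is odd, then $\theta(0+)=0$. Each case is a contradiction.
\end{proof}

In the radial sector one coefficient in \eqref{system} is negative, and the argument breaks down. The following comparison principle replaces it.

\begin{prop}\label{p:radial}
Let $d\ge2$ and let $Q$ be a ground state. Assume that there is a real radial $z\in H^2(\R^d)$ with the following properties:
\begin{enumerate}
\item[\rm(i)] $L_+z=-\Phi Q$, where $\Phi=\Phi(r)$ is bounded, positive and non-increasing;
\item[\rm(ii)] the function $n(r)=\int_0^r\rho Qz\,\rd t$ is positive for all $r>0$, and
\[
  \liminf_{r\to\infty}e^{2\sqrt\omega\,r}n(r)>0 .
\]
\end{enumerate}
Then no embedded eigenvalue of $S$ has a radial eigenfunction.
\end{prop}

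\begin{proof}
Suppose that $(v,w)$ is a radial solution of \eqref{vw} in $H^2$ with $\la>\omega$, normalized by \eqref{vwasymp}. By Lemma~\ref{l:system} with $c=0$,
\begin{equation}\label{m}
  m'=-\rho Qw,\qquad m(0)=0,\qquad\theta'=-\frac{\la m}{\rho Q^2}.
\end{equation}
The function $m(r)=\int_r^\infty\rho Qw\,\rd t$ is positive for large $r$. Since $\kappa>\sqrt\omega$, assumption (ii) implies that $m/n\to0$ as $r\to\infty$.

Let $\nu$ be the finite positive measure on $(0,\infty]$ with $\nu((r,\infty])=\Phi(r)$ for almost all $r$. If $\chi$ is absolutely continuous, $\chi(0)=0$ and $\chi'\in L^1(0,\infty)$, then
\begin{equation}\label{parts}
  \int_0^\infty\Phi\chi'\,\rd r=\int_{(0,\infty]}\chi\,\rd\nu,\qquad
  \int_0^\infty\theta\chi'\,\rd r=\la\int_0^\infty\frac{m\chi}{\rho Q^2}\,\rd r .
\end{equation}
The first identity is Fubini's theorem. The second one follows from \eqref{m} and $\theta(\infty)=0$ by integration by parts.

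\smallskip
\emph{Case 1: $m>0$ on $(0,\infty)$.} By \eqref{parts},
\begin{align*}
  (L_+w,z)&=-\la\int_0^\infty\theta n'\,\rd r=-\la^2\int_0^\infty\frac{mn}{\rho Q^2}\,\rd r<0,\\
  (w,L_+z)&=\int_0^\infty\Phi m'\,\rd r=\int m\,\rd\nu\ge0 .
\end{align*}
This contradicts the symmetry of $L_+$.

\smallskip
\emph{Case 2: $m$ has a zero in $(0,\infty)$.} Let $r_1$ be the largest one. The quotient $m/n$ is positive on $(r_1,\infty)$ and tends to zero at both ends. So it attains its maximum $\alpha>0$ over this interval at some point $b$. Define
\[
  \varphi=(\alpha n-m)\one_{(b,\infty)},\qquad y=(\alpha z+w)\one_{(b,\infty)} .
\]
The function $\alpha n-m$ vanishes at $b$ together with its derivative, which equals $\rho Q(\alpha z+w)$. Hence $y\in H^1(\R^d)$ and $\varphi'=\rho Qy$. Moreover, $0\le\varphi\le\alpha n$, and $\varphi>0$ for large $r$. Set
\[
  N=\int n\,\rd\nu,\qquad M=\int\varphi\,\rd\nu,\qquad
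  E=\la^2\int_b^\infty\frac{m\varphi}{\rho Q^2}\,\rd r .
\]
Then $0\le M\le\alpha N$ and $E>0$. Green's formula, $y(b)=0$ and \eqref{parts} yield
\begin{gather*}
  \fl[z,z]=-\int_0^\infty\Phi n'\,\rd r=-N,\qquad
  \fl[z,y]=-\int_0^\infty\Phi\varphi'\,\rd r=-M,\\
  \fl[y,y]=-\int_b^\infty(\alpha\Phi+\la\theta)\varphi'\,\rd r=-\alpha M-E .
\end{gather*}
Since $M^2\le\alpha MN$, we obtain for every $t\in\R$ that
\begin{equation}\label{neg}
  \fl[y+tz,y+tz]=-E-\bigl(\alpha M+2tM+t^2N\bigr)\le-E<0 .
\end{equation}

Let $e>0$ be the eigenfunction for the negative eigenvalue $\mu$ of $L_+$. We have $\mu(z,e)=-(\Phi Q,e)\ne0$, so $y+tz$ is orthogonal to $e$ for some real $t$. As $\mu$ is the only negative eigenvalue, $\fl$ is non-negative on the orthogonal complement of $e$. This contradicts \eqref{neg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first exclude embedded eigenvalues. By Proposition~\ref{p:nonradial} we may assume that $d\ge2$, and it remains to find a function $z$ as in Proposition~\ref{p:radial}.

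Assume (b). Put $\gamma=2/\sigma\ge d$ and
\begin{equation}\label{z}
  z=\gamma Q+2\,x\cdot\nabla Q .
\end{equation}
From \eqref{Q} we get
\[
  L_+Q=-2g'(Q^2)Q^3,\qquad L_+(x\cdot\nabla Q)=-2\Delta Q=-2\bigl(\omega-g(Q^2)\bigr)Q .
\]
Hence $z\in H^2$ and $L_+z=-\Phi Q$ with
\[
  \Phi=4\omega+2\gamma\bigl(Q^2g'(Q^2)-\sigma g(Q^2)\bigr).
\]
By (b) this function of $r$ is non-increasing, and its limit at infinity is $4\omega$. Furthermore,
\[
  n(r)=r^dQ(r)^2+(\gamma-d)\int_0^r\rho Q^2\,\rd t\ge r^dQ(r)^2 .
\]
In view of \eqref{Qasymp}, both (i) and (ii) hold.

Now assume (c), so that $\Phi=1$. If $I$ is a component of $\{r\ge0:z(r)>0\}$, then $z\one_I\in H^1$ and
\[
  \fl[z\one_I,z\one_I]=-\int_I\rho Qz\,\rd r<0 .
\]
Two components would produce a two-dimensional subspace on which $\fl$ is negative. So there is only one, and it contains $0$. Consequently $n$ first increases from zero and is non-increasing afterwards, with limit $(z,Q)>0$. This gives (ii).

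Finally, let $\la\ne0$ be any eigenvalue and let $(v,w)\ne0$ solve \eqref{vw}. If $L_-v=0$, then $w=0$ and hence $v=0$. Therefore $-\la(w,v)=(L_-v,v)>0$. Multiplying this by $-\la(v,w)=(L_+w,w)\in\R$, we see that $\la^2$ is real. If $\la$ is imaginary, then \eqref{GLMPT} implies $|\la|\le\|B\|$.
\end{proof}

%=====================================================================
\section{A stable ground state with an embedded eigenvalue}\label{sec:counter}
%=====================================================================

\noindent
We now show that Theorem~\ref{t:main} fails for $d\ge2$ if the conditions (b) and (c) are dropped.

\begin{thm}\label{t:counter}
Let $d\ge2$ and $\omega=1$. There exist a real-valued $g\in C_c^\infty(0,\infty)$ and a ground state $Q$ with the following properties:
\begin{enumerate}
\item[\rm(i)] $\ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}$;
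\item[\rm(ii)] the radial solution $z\in H^2$ of $L_+z=-Q$ satisfies $(z,Q)>0$;
\item[\rm(iii)] $S$ has an eigenvalue $\la>1$.
\end{enumerate}
The eigenvalue can be made arbitrarily large.
\end{thm}

\begin{rem}
Together with the condition on the negative spectrum of $L_+$, properties (i) and (ii) are the standard sufficient conditions for orbital stability \cite{GSS87}. We do not claim that $Q$ minimizes the action globally. By Theorem~\ref{t:main} we must have $z(0)\le0$, so the amplitude condition in (c) cannot be omitted.
\end{rem}

The profile will be almost constant in a ball and small outside. In a thin shell it drops in two steep steps which are separated by a terrace. As the thickness of the shell tends to zero, \eqref{system} turns into a system which can be solved by hand. We start with this limit system.

Let $q(s)=s$ on $[0,1]$, $q(s)=1$ on $[1,2]$ and $q(s)=s-1$ on $[2,3]$. Given $\theta_0,\Lambda,\tau>0$, consider on $[0,3]$ the problem
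\begin{equation}\label{limit}
\begin{gathered}
  \dot\theta=\frac{\Lambda m}{q^2},\qquad\dot m=q\dot q\,\psi,\qquad
  \dot\psi=\tau\one_{[1,2]}\,\Xi,\qquad
  \dot\Xi=\Lambda q\dot q\,\theta-(d-1)\dot q^{\,2}\psi,\\
  (\theta,m,\psi,\Xi)(0)=(\theta_0,0,1,0),
\end{gathered}
\end{equation}
where the dot stands for $\rd/\rd s$.

\begin{lem}\label{l:limit}
Problem \eqref{limit} has a unique absolutely continuous solution. For every $\theta_0>0$, the map $F(\Lambda,\tau)=(m(3),\Xi(3))$ has a zero $(\Lambda_*,\tau_*)\in(0,\infty)^2$ at which its Jacobian does not vanish, and
\begin{equation}\label{strict}
  \frac{16}{9\tau_*}>\frac{10}9(d-1).
\end{equation}
\end{lem}

\begin{proof}
On $[0,1]$ we find successively $\psi=1$, $m=s^2/2$, $\theta=\theta_0+\Lambda s/2$ and
\[
  \Xi(1)=\tfrac12\theta_0\Lambda+\tfrac16\Lambda^2-(d-1).
\]
On $[1,2]$ the functions $m$ and $\Xi$ are constant. Thus $\theta(2)=\theta_0+\Lambda$ and $\psi(2)=\beta:=1+\tau\Xi(1)$. On $[2,3]$ we have $\psi=\beta$ and $m=\frac12+\frac\beta2(q^2-1)$, so that $m(3)=\frac12(1+3\beta)$.

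For $\beta=-\frac13$ we obtain on $[2,3]$
\[
  m=\frac{4-q^2}6,\qquad\theta=\theta_0+\Lambda+\frac\Lambda6\Bigl(5-\frac4q-q\Bigr),
\]
and then
\[
  \Xi(3)=2\theta_0\Lambda+\tfrac{67}{36}\Lambda^2-\tfrac23(d-1).
\]
Since $d\ge2$, this polynomial has a simple positive zero $\Lambda_*$. For $\Lambda=\Lambda_*$,
\[
  \Xi(1)=-\tfrac56(d-1)-\tfrac{43}{144}\Lambda_*^2<0,
\]
and $\beta=-\frac13$ corresponds to $\tau_*=4/(3|\Xi(1)|)$. Near this point $(\Lambda,\beta)$ are local coordinates, in which the Jacobian matrix of $F$ is triangular and invertible. Finally,
\[
  \frac{16}{9\tau_*}=\frac43|\Xi(1)|=\frac{10}9(d-1)+\frac{43}{108}\Lambda_*^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:counter}]
Let $k$ be the decaying radial solution of $\Delta k=k$ on $\R^d\setminus\{0\}$ with $k(1)=1$. Then $k>0$, $k'<0$, and $k'/k$ is bounded on $[1,\infty)$. Apply Lemma~\ref{l:limit} with $\theta_0=-k'(1)$, and fix a closed disc $\mathcal D\subset(0,\infty)^2$ centred at $(\Lambda_*,\tau_*)$ which contains no other zero of $F$. For small $\delta>0$ and $(\Lambda,\tau)\in\mathcal D$ set
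\[
  \la=\Lambda/\delta,\qquad K=\delta^{-2},\qquad r_0=1-3\delta,\qquad s=(1-r)/\delta .
\]
We refer to $r\le r_0$, $r_0\le r\le1$ and $r\ge1$ as the core, the shell and the tail. The shell corresponds to $0\le s\le3$. All estimates and limits as $\delta\to0$ are uniform on $\mathcal D$.

\smallskip
\emph{Step 1: the profile and the nonlinearity.}
Let $j$ be the smooth radial solution of $\Delta j=K^2j$ on $\R^d$ with $j(0)=1$. Then $j'>0$ for $r>0$. Choose $\varepsilon>0$ such that $\varepsilon(j'+|j''|)\le K^{-2}$ on $[0,1]$. Define
\[
  P=\chi_0\,\varepsilon j'+\chi_1\,\delta^{-1}+\chi_2\,\tau^{-1/2}-\chi_3\,\delta k',\qquad
  Q(r)=\int_r^\infty P\,\rd t .
\]
Here $(\chi_i)$ is a smooth non-negative partition of unity which does not depend on $(\Lambda,\tau)$. We require that $\chi_0=1$ in the core and $\chi_3=1$ in the tail. Outside a small set $\mathcal N$ of values of $s$, we require that $\chi_1=1$ for $s\in(0,1)\cup(2,3)$ and $\chi_2=1$ for $s\in(1,2)$.

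In the shell, $P$ has a positive lower bound which depends on $\delta$ but not on the partition. So we can arrange that $\int_{\mathcal N}(1+P^{-2})\,\rd s\le\delta$. As functions of $s\in[0,3]$ we then have $0<\dot Q=\delta P\le1$, $Q\ge\delta$, and
\begin{equation}\label{conv}
  Q\to q\ \text{ uniformly},\qquad\dot Q\to\dot q\ \text{ in }L^2,\qquad
  P^{-2}\to\tau\one_{[1,2]}\ \text{ in }L^1 .
\end{equation}
In the tail $Q=\delta k$. In the core $Q=C_0-\varepsilon j$ with a constant $C_0$, and $Q\to2$ uniformly there.

Since $Q$ is smooth and $Q'<0$ for $r>0$, the relation $g(Q^2)=1-\Delta Q/Q$ defines a smooth function $g$ on $(0,Q(0)^2)$. It vanishes on $(0,\delta^2]$. In the core $\Delta Q=K^2(Q-C_0)$, so $g$ extends smoothly beyond $Q(0)^2$. We extend it to an element of $C_c^\infty(0,\infty)$. Then $Q$ is a profile with $\omega=1$, and
\begin{equation}\label{ops}
  L_+=-\Delta+K^2\ \text{ in the core},\qquad L_\pm=-\Delta+1\ \text{ in the tail}.
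\end{equation}

\smallskip
\emph{Step 2: the outer solution.}
With $\kappa=\sqrt{1+\la}$, the functions
\[
  v=w=\theta_0\,\delta\,k(\kappa r)/k(\kappa)
\]
solve \eqref{vw} in the tail. Continue this solution to the shell, use the variables \eqref{vars}, and put $\Xi=\delta\Pi$. At $r=1$ we have
\[
  \theta=\theta_0,\qquad\psi=1,\qquad m=\int_1^\infty\rho Qw\,\rd r=O(\delta^2),\qquad\Xi=O(\delta^3\kappa)=o(1).
\]
In the shell, \eqref{system} with $c=0$ reads
\begin{equation}\label{shell}
  \dot\theta=\frac{\Lambda m}{\rho Q^2},\quad\dot m=\rho Q\dot Q\psi,\quad
  \dot\psi=\frac{\Xi}{\rho P^2},\quad
  \dot\Xi=\Lambda\rho Q\dot Q\theta-\frac{d-1}{r^2}\rho\dot Q^2\psi .
\end{equation}
The second equation and $Q\ge\delta$ give
\begin{equation}\label{foot}
  |m(s)|/Q(s)^2\le C+\max_{[0,s]}|\psi|
\end{equation}
with $C$ independent of $\delta$. By \eqref{conv}, \eqref{foot} and Gronwall's inequality the solutions are uniformly bounded. The right-hand sides in \eqref{shell} are uniformly integrable, so the solutions are also equicontinuous.

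Along any sequence with $\delta\to0$ and convergent parameters $(\Lambda,\tau)$, every uniform limit solves \eqref{limit}. For the first equation this follows from \eqref{foot} by dominated convergence. Since the solution of \eqref{limit} is unique, the value of $(m,\Xi)$ at $s=3$ converges to $F(\Lambda,\tau)$, uniformly on $\mathcal D$. Let $\theta_1$ and $\psi_1$ be the values of $\theta$ and $\psi$ at $s=3$. They remain bounded as $\delta\to0$.

\smallskip
\emph{Step 3: the inner solution.}
Let $G$ be the inverse of $-\Delta+K^2$ in the core with Dirichlet boundary condition. By the maximum principle its norm on continuous functions is at most $K^{-2}$. Consider the equations
\[
  w=\psi_1P(r_0)\frac{j}{j(r_0)}-\la G(Q\theta),\qquad
  \theta(r)=\theta_1-\la\int_r^{r_0}\frac1{\rho Q^2}\Bigl(\int_0^t\rho Qw\Bigr)\rd t
\]
for continuous radial functions in the core. Inserting the first equation into the second one, we obtain an equation for $\theta$ whose linear part has norm $O(\la^2K^{-2})=O(\delta^2)$. So there is a unique solution for small $\delta$. It depends continuously on $(\Lambda,\tau)$, and
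\[
  \|\theta\|_\infty=O(1),\qquad\|w\|_\infty=O(\delta^3).
\]

By \eqref{gs} and \eqref{ops}, the pair $v=Q\theta$, $w$ solves \eqref{vw} in the core, including the origin. At $r_0$ it satisfies $\theta=\theta_1$ and $\psi=\psi_1$. Moreover,
\[
  m(r_0)=-\int_0^{r_0}\rho Qw\,\rd r=O(\delta^3),\qquad
  (\rho w')(r_0)=\int_0^{r_0}\rho\,(K^2w+\la v)\,\rd r=O(\delta^{-1}).
\]
As $P(r_0)$ and $P'(r_0)$ are $O(\delta^4)$, it follows that $\Pi(r_0)=O(\delta^3)$.

\smallskip
\emph{Step 4: matching.}
Let $F_\delta(\Lambda,\tau)$ be the difference between the values of $(m,\delta\Pi)$ at $r_0$ for the outer and for the inner solution. The map $F_\delta$ is continuous, and $F_\delta\to F$ uniformly on $\mathcal D$. By Lemma~\ref{l:limit} the Brouwer degree of $F$ on $\mathcal D$ is $\pm1$. Hence $F_\delta$ has a zero $(\Lambda_\delta,\tau_\delta)$ for all small $\delta$, and these zeros converge to $(\Lambda_*,\tau_*)$.

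From now on we use these parameters. The inner and the outer solution then have the same Cauchy data at $r_0$. Together they form a non-zero, exponentially decaying solution of \eqref{vw} on $\R^d$ with $\la=\Lambda_\delta/\delta$. This proves (iii) and the last statement of the theorem.

\smallskip
\emph{Step 5: stability.}
We claim that for small $\delta$
\begin{equation}\label{coercive}
  \fl[y,y]>0\qquad\text{for all radial }y\in H^1\setminus\{0\}\text{ with }(y,Q)=0 .
\end{equation}
Otherwise, along a sequence $\delta\to0$, there are real radial $y\ne0$ with $(y,Q)=0$ and $\fl[y,y]\le0$. By \eqref{ops} they cannot vanish identically in the shell. So we can write $y=P\psi$ there and assume that $\max_{0\le s\le3}|\psi|=1$.

By \eqref{gs}, the contribution of the shell to $\fl[y,y]$ equals
\[
  \int_{r_0}^1\rho P^2\Bigl(\psi'^2-\frac{d-1}{r^2}\psi^2\Bigr)\rd r+\bigl[\rho PP'\psi^2\bigr]_{r_0}^1,
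\]
and the boundary terms are $O(\delta^2)$. Multiplying $\fl[y,y]\le0$ by $\delta$ and using \eqref{ops}, we get
\begin{equation}\label{energy}
  \int_0^3\rho P^2\dot\psi^2\,\rd s+\delta K^2\|y\|_{\rm core}^2+\delta\|y\|_{\rm tail}^2
  \le(d-1)\int_0^3\frac{\rho}{r^2}\dot Q^2\psi^2\,\rd s+O(\delta^3),
\end{equation}
where the norms are $L^2$-norms. The right-hand side is bounded. Hence the core contributes $O(\delta^{-1/2}K^{-1})$ to $(y,Q)$, and the tail contributes $O(\delta^{1/2})$. Therefore
\begin{equation}\label{constraint}
  \int_0^3\rho Q\dot Q\,\psi\,\rd s\to0 .
\end{equation}

For $s_1<s_2$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
  |\psi(s_2)-\psi(s_1)|^2\le\int_0^3\rho P^2\dot\psi^2\,\rd s\int_{s_1}^{s_2}\frac{\rd s}{\rho P^2}.
\end{equation}
By \eqref{conv}, after passing to a subsequence, $\psi$ converges uniformly to a constant $\beta_1$ on $[0,1]$ and to a constant $\beta_2$ on $[2,3]$. Now \eqref{constraint} gives $\beta_1+3\beta_2=0$, while \eqref{energy} and \eqref{CS} give
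\[
  (\beta_1-\beta_2)^2/\tau_*\le(d-1)(\beta_1^2+\beta_2^2).
\]
By \eqref{strict} this forces $\beta_1=\beta_2=0$. Then the right-hand side of \eqref{energy} tends to zero, and \eqref{CS} shows that $\psi\to0$ uniformly on $[0,3]$. This contradicts the normalization, and \eqref{coercive} is proved.

In the sector $\ell=1$ the operator $L_+$ has the positive eigenfunction $P$ with eigenvalue zero. So it is non-negative with a simple kernel in this sector, and it is positive in the sectors $\ell\ge2$. As $\partial_1Q$ changes sign, zero is not the bottom of the spectrum of $L_+$. Thus there is a negative eigenvalue in the radial sector, and by \eqref{coercive} there is no further non-positive one. Hence $Q$ is a ground state and (i) holds.

The radial solution $z$ of $L_+z=-Q$ is $\fl$-orthogonal to every radial $y$ with $(y,Q)=0$, and $\fl[z,z]=-(z,Q)$. By \eqref{coercive} we have $(z,Q)\ne0$, so $z$ and these $y$ span all radial functions in $H^1$. If $(z,Q)$ were negative, $\fl$ would be positive on this whole space, which is not the case. This proves (ii).
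\end{proof}

%=====================================================================
\section{Application to power nonlinearities}\label{sec:power}
%=====================================================================

\noindent
Let $g(s)=s^{(p-1)/2}$, where $1<p<\infty$ if $d\le2$, and $1<p<\frac{d+2}{d-2}$ if $d\ge3$. For each $\omega>0$ equation \eqref{Q} has exactly one positive radial solution in $H^1$ \cite{K89}. It is a profile, and $L_+$ has exactly one negative eigenvalue; see \cite{CGNT07,W85}. So it is a ground state in our sense.

\begin{thm}\label{t:power}
For all these values of $d$, $p$ and $\omega$, the linearization $S$ of
\[
  i\partial_t\Psi+\Delta\Psi+|\Psi|^{p-1}\Psi=0
\]
at the ground state has no embedded eigenvalues. Its point spectrum is contained in $[-\omega,\omega]\cup i[-b,b]$, where $b=\frac{p-1}2Q(0)^{p-1}$.
\end{thm}

\begin{proof}
We have $sg'(s)-\sigma g(s)=\bigl(\frac{p-1}2-\sigma\bigr)s^{(p-1)/2}$. So condition (b) of Theorem~\ref{t:main} holds with $\sigma=\min\{\frac{p-1}2,\frac2d\}$. Moreover, $\|B\|=b$.
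\end{proof}

The method also covers the energy-critical exponent. Let $d\ge3$, $p=\frac{d+2}{d-2}$, $\omega=0$ and
\[
  Q(r)=\Bigl(1+\frac{r^2}{d(d-2)}\Bigr)^{-(d-2)/2},
\]
and define $S$ by \eqref{entries} as before. Its essential spectrum is now the whole real line.

\begin{thm}\label{t:critical}
In the energy-critical case $S$ has no non-zero real eigenvalues.
\end{thm}

\begin{proof}
The potentials in $L_\pm$ are $O(r^{-4})$, so Lemma~\ref{l:asymp} holds for all $\la>0$. Since $Q$ and $P$ decay like powers of $r$, the functions \eqref{vars} decay exponentially. Thus the proof of Proposition~\ref{p:nonradial} is unchanged.

The function $Q$ is an extremal of the Sobolev inequality \cite{Ta76}. Hence $\fl$ is non-negative on a hyperplane, and $\fl[Q,Q]<0$. So $L_+$ has exactly one negative eigenvalue, with an exponentially decaying eigenfunction $e>0$. Both $\fl$ and $(\cdot,e)$ are continuous on $\dot H^1(\R^d)$. By density, $\fl$ is non-negative on $\{y\in\dot H^1:(y,e)=0\}$.

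Take $z$ from \eqref{z} with $\gamma=d$. Then $z\in\dot H^1$,
\[
  \Phi=\frac8{d-2}\,Q^{4/(d-2)},\qquad n=r^dQ^2,\qquad m/n\to0 .
\]
The identities \eqref{parts} remain valid for $\chi=m,n,\varphi$, because $\Phi\chi'$ is integrable, $\Phi(\infty)=0$, and $\theta$ decays exponentially. The boundary terms at infinity in Green's formula vanish, because $\rho zz'=O(r^{2-d})$. So the proof of Proposition~\ref{p:radial} applies with $\dot H^1$ in place of $H^1$.
\end{proof}

\begin{ex}
Theorem~\ref{t:main} also applies to other nonlinearities in common use. For $g\in C^2(0,\infty)$, condition (b) says that $s^{1-\sigma}g'(s)$ is non-decreasing on $(0,Q(0)^2]$. With a sufficiently small $\sigma$ this holds in the following cases:
\begin{enumerate}
\item[1.] $g(s)=\sum_{j=1}^Ja_js^{b_j}$ with $a_j,b_j>0$, for every ground state;
\item[2.] the cubic--quintic nonlinearity $g(s)=s-s^2$, if $Q(0)<\frac12$;
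\item[3.] the saturable nonlinearity $g(s)=s/(1+s)$, if $Q(0)<1$.
\end{enumerate}
In the last two cases and for larger amplitudes, Proposition~\ref{p:nonradial} settles the dimension $d=1$ and all non-radial sectors. The radial sector for $d\ge2$ is then settled here only if the hypothesis of Proposition~\ref{p:radial} can be verified, for instance through condition~(c).
\end{ex}

Let us compare Theorem~\ref{t:power} with the results quoted in the introduction. It contains the statements on embedded eigenvalues in \cite{KS06,P01} for $d=1$, those in \cite{AS11,MS11} for pure powers, and that of \cite{LY25} for $d=p=3$. For a power nonlinearity, the absence of embedded eigenvalues therefore no longer has to be assumed in results such as those of \cite{ES06,S09}. Hypotheses on the thresholds $\pm\omega$ and on eigenvalues in the gap $(-\omega,\omega)$ are separate matters. For general nonlinearities in dimension $d\ge2$, Theorem~\ref{t:counter} shows that the absence of embedded eigenvalues cannot be deduced from the usual stability and non-degeneracy conditions.

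\end{document}
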